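\documentclass[11pt,oneside]{amsart}
\usepackage[top=25mm, bottom=25mm, left=20mm, right=20mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The binary Goldbach problem for fractional powers of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for almost every $c\in(1,14/13)$, every sufficiently large integer has the form $\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor$ with $p_1,p_2$ prime. Earlier results required three primes, allowed one variable to be composite, or omitted an exceptional set of integers. The exponents in $(1,\theta)$ for which the statement fails form a set whose Hausdorff dimension tends to zero as $\theta\to1$. For almost every $c$ in the same range we also obtain the expected asymptotic formula for the Piatetski-Shapiro inequality $|p_1^c+p_2^c-\lambda|\le\eta$, valid for all large real $\lambda$. On the minor arcs we compose the curves $x^c+z^c=r^c$ belonging to different exponents and apply decoupling for the moment curve to the resulting family.
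\end{abstract}
\maketitle

\section{Introduction}
\subsection{The binary Goldbach problem for $\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor$}
Our main result is a binary Goldbach theorem for fractional powers of primes with only finitely many exceptional integers.

\begin{theorem}[Binary Goldbach theorem for $(\lfloor p^c\rfloor)_{p\in\mathbb P}$]\label{basic}
For almost every $c\in(1,14/13)$, every sufficiently large integer $N$ can be written as
\begin{equation}\label{eqn}
N=\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor,\qquad p_1,p_2\text{ prime.}
\end{equation}
\end{theorem}

The corresponding equation with three primes was solved by Laporta and Tolev \cite{LT} for $c\in(1,17/16)$. Bahnson, Daskalakis, Dohadwala and Shah \cite{BDDS} extended this, for smaller exponents, to regularly varying functions, using the exponential sum estimates behind their ergodic theorem along $\lfloor p^c\rfloor$.

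With two summands the known results parallel those for Goldbach's conjecture. Laporta \cite{Lap} showed that \eqref{eqn} is solvable for almost all $N$ when $c\in(1,17/16)$; see Baker \cite{Bak2} for further bounds on the exceptional set. To reach every large $N$, the primality conditions have had to be relaxed. Deshouillers \cite{Des} and Konyagin \cite{Kon} treated two integers, for $c<4/3$ and $c<3/2$ respectively. Kumchev \cite{Kum} treated a prime and an integer for $c<16/15$, and Petrov and Tolev \cite{PT} a prime and an almost prime for $c<29/28$. As far as we know, it was open whether there is any $c>1$ for which \eqref{eqn} is solvable for all large $N$.

Theorem~\ref{basic} follows from a more precise statement. Put $\gamma=1/c$ and
\[
R_c(N)=\sum_{\lfloor p_1^c\rfloor+\lfloor p_2^c\rfloor=N}\log p_1\log p_2,\qquad
\mathfrak d(\theta)=\frac{7+56(1-1/\theta)}{11}.
\]
The expected order of $R_c(N)$ is $N^{2\gamma-1}$. For $\theta>1$ we have $\mathfrak d(\theta)<1$ exactly when $\theta<14/13$.

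\begin{theorem}[Dimension of the set of exceptional exponents]\label{MT}
Let $\mathcal E$ be the set of $c>1$ for which $\liminf_{N\to\infty}N^{1-2\gamma}R_c(N)=0$. Then
\[
\dim_H\big(\mathcal E\cap(1,\theta)\big)\le\mathfrak d(\theta)\quad\text{for all }\theta\in(1,14/13),\qquad\text{and}\qquad
\lim_{\theta\to1^+}\dim_H\big(\mathcal E\cap(1,\theta)\big)=0.
\]
\end{theorem}

\subsection{The Piatetski-Shapiro inequality with two primes}
Piatetski-Shapiro \cite{PS} introduced the least number $H(c)$ of primes for which $|p_1^c+\dots+p_k^c-\lambda|\le\eta$ is solvable for every fixed $\eta>0$ and all large real $\lambda$. He proved that $H(c)\le5$ for $c\in(1,3/2)$, and Tolev \cite{Tol} that $H(c)\le3$ for $c\in(1,15/14)$. See \cite{Bak1} for wider ranges, and for two primes and almost all $\lambda$. Trivially $H(c)\ge2$. The next theorem shows that $H(c)=2$ for almost every $c\in(1,14/13)$.

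\begin{theorem}[Asymptotic formula for the binary inequality]\label{ineq}
Let $\theta\in(1,14/13)$. For all $c\in(1,\theta)$ outside a set of Hausdorff dimension at most $\mathfrak d(\theta)$, we have
\[
\sum_{|p_1^c+p_2^c-\lambda|\le\eta}\log p_1\log p_2\sim2\eta\,\frac{\Gamma(1+\gamma)^2}{\Gamma(2\gamma)}\,\lambda^{2\gamma-1}
\]
as $\lambda\to\infty$ through the reals, uniformly for $\lambda^{1-\theta/c}\le\eta\le1$.
\end{theorem}

All three theorems rest on one minor arc estimate. For $b=(c,r)$ and $D\ge2$ let
\[
\phi_b(x)=(r^c-x^c)^{1/c},\qquad \mathcal D=\{(c,r,x):c>0,\ 0<x<r<4\},\qquad \mu_D=\frac1D\sum_{p\le4D}\log p\ \delta_{p/D}.
\]
Each $\phi_b$ is an involution of $(0,r)$. In subsection~\ref{two} we define an open set $\mathcal O\subseteq\mathcal D$ of nondegenerate points. Membership in $\mathcal O$ depends only on $c$ and $x/r$, and for each $c\ne1$ the excluded values of $x/r$ have no accumulation point in $(0,1)$. We write $\psi_T(x)=T\psi(Tx)$.

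\begin{proposition}[Minor arc estimate]\label{Minor}
Let $s\in(0,1)$, $\theta\in(1,14/13)$ and $\chi\in C_c^\infty(\mathcal D)$. Assume one of the following:
\begin{itemize}
\item[i)] $\supp\chi\subseteq\mathcal O$ and $s>\mathfrak d(\theta)$;
\item[ii)] $\theta$ is sufficiently close to $1$ in terms of $s$ and $\chi$.
\end{itemize}
Then there is $\delta>0$ with the following property. Let $D^{1/3}\le T\le D^\theta$, let $\psi$ be a Schwartz function with spectrum in $\{1/2\le|\xi|\le2\}$, and let $\nu$ be a measure on $\R$ with $\nu(J)\le|J|^s$ for every interval $J$. Then
\begin{equation}\label{minorest}
\int\sup_r\Big|\int\chi(c,r,x)\,(\mu_D*\psi_T)(\phi_{c,r}(x))\,d\mu_D(x)\Big|\,d\nu(c)\lesssim T^{-\delta}.
\end{equation}
The implied constant depends only on $s,\theta,\chi$ and finitely many Schwartz seminorms of $\psi$.
\end{proposition}

\subsection{Strategy of the proofs}
Averaging over the exponent is not a new idea; see Balog \cite{Bal} and Guo, Guo and Lu \cite{GGL} for other problems involving $\lfloor p^c\rfloor$. The difficulty here is the supremum over $r$ inside the integral \eqref{minorest}. We describe informally how it is handled.

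Let the primes have size $D$, and put $T=D^c$ and $L=T/D$. Divide the $(c,r)$-plane into cells of side $1/T$, and call a cell bad if the minor arcs compete there with the main term. Parseval's identity allows about $TL^2$ bad cells, which is enough for one to lie above every $c$.

Suppose that there are $B$ bad cells $b$ with distinct exponents, and let $g=\mu_D*\psi_T$. All the functions $g\circ\phi_b$ correlate with the same measure $\mu_D$, so they correlate with each other, at a level of about $1/L$. In other words, $g$ correlates with $g\circ w$ for the $B^2$ maps $w=\phi_{b'}\circ\phi_b$. These maps belong to a four-parameter family. Decoupling in $L^{12}$ shows that only about $TL^{14}$ separated members of such a family can have this property. Hence $B\lesssim T^{1/2}L^7$, which is $o(T)$ when $c<14/13$. Longer compositions give the second assertion of Theorem~\ref{MT}. The minor arc argument uses only that the primes are integers. Their distribution enters on the major arc, through the prime number theorem in short intervals.

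Passing to compositions of maps is familiar from the work of Elekes and R\'onyai \cite{ER} and from the spectral gap theorems of Bourgain and Gamburd \cite{BG} and Bourgain and Yehudayoff \cite{BY}. Our estimate for averages over curves, Lemma~\ref{curves}, is a variant of the local smoothing and restricted projection estimates of Chen, Guo and Yang \cite{CGY} and Gan, Guo and Wang \cite{GGW}; see also Zahl \cite{Zahl}. Its proof combines the theorem of Bourgain, Demeter and Guth \cite{BDG} with an iteration of the kind used in \cite{PrS,BHS}. We give it in full, because we need explicit control near degenerate points and must exploit the arithmetic structure of $g$.

Section~\ref{count} deduces the theorems from Proposition~\ref{Minor}. Section~\ref{minorsec} deduces the proposition from Lemma~\ref{curves}, which is proved in Section~\ref{decsec}.

\subsection{Some remarks on the remaining cases}
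One expects Theorem~\ref{basic} to hold for every $c\in(1,2)$. It fails for $c\ge2$, since there are too few pairs of primes. Our method does not settle any prescribed value of $c$, and we do not expect $14/13$ to be its limit. For \eqref{eqn} we obtain a lower bound of the expected order but no asymptotic formula. Such a formula would also require the distribution of the fractional parts $\{p_1^c\}$ among the pairs counted in Theorem~\ref{ineq}.

\subsection{Notation}
The symbols $\lesssim$, $\gtrsim$ and $\simeq$ denote inequalities up to constant factors, and $X\lessapprox Y$ means that $X\lesssim_\eps T^\eps Y$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_k(T^{-k})$ for every $k$. The letters $p,p_1,p_2$ denote primes, $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x\in\R$ to $\Z$. The spectrum of a function is the support of its distributional Fourier transform. We write $\Wr$ for a Wronskian. We fix a Schwartz function $\Phi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

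\section{Counting pairs of primes}\label{count}
In this section we assume Proposition~\ref{Minor} and prove Theorems~\ref{MT} and~\ref{ineq}. Let $\mathbb P(X,H)$ be the set of pairs of primes with $X\le(p_1^c+p_2^c)^\gamma\le X+H$.

\begin{lemma}[Weighted asymptotic formula]\label{local}
Let $\mathcal C\subseteq[1,2]$ be a compact interval and let $0\le\omega\in C_c^\infty(0,1)$. Let $\chi\in C_c^\infty(\mathcal D)$ satisfy $\chi(b,x)=\omega(x/r)\partial_r\phi_b(x)$ for $b\in\mathcal C\times[1/2,3]$. Suppose that Proposition~\ref{Minor} applies to $s,\theta,\chi$, and let $1<\theta_1<\theta$. Then for all $c\in\mathcal C$ outside a set of Hausdorff dimension at most $s$, we have
\begin{equation}\label{weighted}
\sum_{\mathbb P(X,H)}\omega(p_1/X)\log p_1\log p_2=XH\Big(\int_0^1\omega(y)(1-y^c)^{\gamma-1}dy+o(1)\Big)
\end{equation}
as $X\to\infty$, uniformly for $X^{1-\theta_1}\le H\le1$.
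\end{lemma}

\begin{proof}
Fix $\theta_2\in(\theta_1,\theta)$ and a smooth $\Psi\ge0$ supported in $[-1,1]$ with integral $1$. Let $D$ be a power of $2$ and $T=D^{\theta_2}$. Put $T_i=2^iD^{1/3}$, and let $i_0$ be maximal with $T_{i_0}\le D^\theta$. Up to a negligible error in $L^\infty$,
\[
\Psi_T=\Psi_T*\Phi_{T_0}+\sum_{i=1}^{i_0}\Psi_T*(\Phi_{T_i}-\Phi_{T_{i-1}}).
\]
The prime number theorem holds in intervals $[x,x+x^{3/5}]$, see \cite{Hux}. Therefore $\mu_D*\Psi_T*\Phi_{T_0}\to1$ uniformly on compact subsets of $(0,4)$ as $D\to\infty$.

The $i$-th summand equals $\psi_{T_i}$, where $\psi$ has spectrum in $\{1/2\le|\xi|\le2\}$ and uniformly bounded Schwartz seminorms. Let $M_D(c)$ be the sum over $i$ of the corresponding suprema in \eqref{minorest}. Then $\int\sum_DM_D\,d\nu<\infty$ for every $\nu$ as in the proposition. By Frostman's lemma, the Borel set $\{\sum_DM_D=\infty\}$ has dimension at most $s$. For every other $c$ we have $M_D(c)\to0$, and so, uniformly in $r$,
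\begin{equation}\label{smoothcount}
\iint\chi(b,x)\Psi_T(\phi_b(x)-z)\,d\mu_D(x)\,d\mu_D(z)=\int\chi(b,x)\,dx+o(1).
\end{equation}

Note that $\partial_r\phi_b(x)=(1-(x/r)^c)^{\gamma-1}\ge1$. For each pair $(x,z)$ that contributes to \eqref{smoothcount}, the function $r\mapsto\partial_r\phi_b(x)\Psi_T(\phi_b(x)-z)$ is therefore a probability density supported within $1/T$ of $(x^c+z^c)^\gamma$. Choose $D$ with $D\le X<2D$. Integrate \eqref{smoothcount} over $r\in[X/D,(X+H)/D]$, first enlarged and then shrunk by $1/T=o(H/D)$ at both ends, and multiply by $D^2$. This gives the upper and lower bounds in \eqref{weighted}. Replacing $\omega(x/r)$ by $\omega(p_1/X)$ costs only $O(\log^2X)$, because the two differ by $O(1/X)$ and $O(X)$ pairs are involved.
\end{proof}

The next lemma disposes of the degenerate points and of the floor functions.

\begin{lemma}[Upper bound sieve]\label{sieve}
Let $c\in(1,14/13)$, let $\mathcal I\subseteq[0,3/4]$ be an interval of positive length, and let $\varrho\in(0,1/2]$. For $X\ge X_0(c,\mathcal I,\varrho)$ and $X^{-1/13}\le H\le1/4$ we have
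\[
\sum_{\substack{(p_1,p_2)\in\mathbb P(X,H)\\ p_1/X\in\mathcal I,\ \|p_1^c\|\le\varrho}}\log p_1\log p_2\le C\varrho|\mathcal I|XH,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $f(n)=(X^c-n^c)^\gamma$. Every pair in the sum satisfies $0\le p_2-f(p_1)\le2H$. Let $Z=X^{1/200}$. We claim that for $d_1,d_2\le Z$,
\begin{multline}\label{lattice}
\#\{(n,m):n/X\in\mathcal I,\ \|n^c\|\le\varrho,\ 0\le m-f(n)\le2H,\ d_1\mid n,\ d_2\mid m\}\\
=\frac{4\varrho|\mathcal I|XH}{d_1d_2}+O_c(X^{7/8}\log^2X).
\end{multline}
Apply the Erd\H os--Tur\'an--Koksma inequality to the points $(f(n)/d_2,n^c)$, and detect $d_1\mid n$ with additive characters. It then suffices to show that $\sum_{n/X\in\mathcal I}e(F(n))=O_c(X^{7/8})$ for
\[
F(n)=an/d_1+jf(n)/d_2+kn^c,\qquad 0\le a<d_1,\quad 0<\max(|j|,|k|)\le X^{1/8}.
\]
We have $|F'|\lesssim X^{1/8+1/13}$ and $F''(n)=(c-1)n^{c-2}G(n)$, where $G=ck-jd_2^{-1}X^cf^{1-2c}$. Discard the terms with $n\le X^{7/8}$. If $j\neq0$, then $|G'|\gtrsim Z^{-1}X^{-c-1/8}$ on the remaining range, and we also discard those $n$ within $X^{7/8}$ of the point where $|G|$ is least. On the at most two intervals that remain, $|F''|\gtrsim_cZ^{-1}X^{-5/4}$. This bound also holds if $j=0$. Van der Corput's estimate \cite[Ch.~V, \S4]{Zyg} bounds the sum over each interval by a constant times
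\[
(1+\max|F'|)(1+\max|F''|^{-1/2})\lesssim_cX^{1/8+1/13+5/8}Z^{1/2}\le X^{7/8}.
\]
This proves \eqref{lattice}.

Take upper bound sieve weights $(\lambda_d)_{d\le Z}$ with $\lambda_1=1$, $|\lambda_d|\le1$, $\sum_{d\mid n}\lambda_d\ge0$ for all $n$, and $\sum_d\lambda_d/d\lesssim1/\log Z$; see \cite[Ch.~6]{IK}. Apply them to both variables. The terms with $p_1\le Z$ contribute $O(Z\log^2X)$. By \eqref{lattice} the sum in the lemma is $O(\varrho|\mathcal I|XH)+O_c(Z^2X^{7/8}\log^4X)$, and the last term is $o(XH)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
Denote the number $\theta$ in the statement by $\theta_1$. Choose $\theta\in(\theta_1,14/13)$ and $s\in(\mathfrak d(\theta),1)$. Since $s$ may be arbitrarily close to $\mathfrak d(\theta_1)$, it suffices to prove the formula outside a set of dimension at most $s$.

Fix a countable family of smooth functions $0\le\omega\le1$ such that, for every compact subset $\mathcal K$ of an open set $U\subseteq(0,1)$, one of them equals $1$ on $\mathcal K$ and has compact support in $U$. Apply Lemma~\ref{local} to each $\omega$ in the family and each interval $\mathcal C$ with rational endpoints for which $\chi$ can be chosen with support in $\mathcal O$. Let $c\in(1,\theta_1)$ lie outside these countably many exceptional sets. Since $\mathcal O$ is open, \eqref{weighted} holds for every $\omega$ in the family whose support avoids the values of $x/r$ excluded from $\mathcal O$ at this $c$.

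Given $\eps>0$, we can choose such an $\omega$ which equals $1$ on $[0,1]$ outside finitely many intervals of total length $\eps$. Consider the pairs in $\mathbb P(X,H)$ with $\omega(p_1/X)\ne1$, where $H\le1/4$. By Lemma~\ref{sieve} with $\varrho=1/2$, those with $p_1\le3X/4$ have total weight $O(\eps XH)$. For the others, $p_2/X$ lies in finitely many subintervals of $[0,3/4]$ of total length $O(\eps^{1/2})$, because the derivative of $(1-y^c)^\gamma$ belongs to $L^2(0,1)$. By the same lemma with the two primes exchanged, their weight is $O(\eps^{1/2}XH)$. Letting $\eps\to0$ we obtain
\[
\sum_{\mathbb P(X,H)}\log p_1\log p_2\sim XH\int_0^1(1-y^c)^{\gamma-1}dy=\frac{\gamma\Gamma(\gamma)^2}{\Gamma(2\gamma)}XH,
\]
uniformly for $X^{1-\theta_1}\le H\le1/4$. To finish, take
\begin{equation}\label{XH}
X=(\lambda-\eta)^\gamma,\qquad H=(\lambda+\eta)^\gamma-X\sim2\gamma\eta\lambda^{\gamma-1}.\qedhere
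\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT}]
Let $1<c<\theta_1<14/13$. We claim that $c\notin\mathcal E$ as soon as \eqref{weighted} holds for one nonzero $\omega$ with $0\le\omega\le1$ and support in $(0,3/4)$.

Define $X$ and $H$ by \eqref{XH}, with $\lambda=N+1$ and a small fixed $\eta>0$. By \eqref{weighted} and Lemma~\ref{sieve} with $\varrho=\eta$, the pairs satisfying
\[
|p_1^c+p_2^c-N-1|\le\eta,\qquad \|p_1^c\|>\eta
\]
have total weight at least $(\frac12\int\omega-C\eta)XH$ for large $N$. This is $\gtrsim N^{2\gamma-1}$ if $\eta$ is small enough. For each such pair, $p_2^c-(N-\lfloor p_1^c\rfloor)$ lies within $\eta$ of $1-\{p_1^c\}\in(\eta,1-\eta)$. Hence $\lfloor p_2^c\rfloor=N-\lfloor p_1^c\rfloor$, which proves the claim.

The first assertion now follows from the preceding proof. For the second, fix one $\omega$ as above and a corresponding $\chi$ for $\mathcal C=[1,2]$. Given $s\in(0,1)$, part ii) of Proposition~\ref{Minor} and Lemma~\ref{local} provide $\theta_1>1$ with $\dim_H(\mathcal E\cap(1,\theta_1))\le s$.
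\end{proof}

\section{Minor arc estimates}\label{minorsec}
We begin by stating the estimate for averages over curves. Let $n\ge2$, and let $w(u,z)=w_u(z)$ be a smooth real function on a neighbourhood of a closed cube in $\R^{n+1}\times\R$. Consider the square matrix
\[
\mathcal J(u,z)=\big(\partial_{u_i}\partial_z^jw(u,z)\big)_{0\le j\le n,\ 1\le i\le n+1},
\]
and let $\mathfrak s(u,z)$ be its least singular value. Fix a constant $C_0$ which is large in terms of $w$. We call a subcube of side $\kappa\le1$ \emph{admissible} if $\mathfrak s\ge C_0\kappa$ at one of its points.

\begin{lemma}[Averages over a family of curves]\label{curves}
Let $q=n(n+1)$, let $T\ge2$, and let $\Omega\times I$ be an admissible cube of side $\kappa\ge T^{-1/4}$. Let $f,g,\sigma$ be functions on $\R$ with $|f|,|g|\lesssim T$ and $|\sigma|\lesssim1$. Assume that $g\in L^2$ has spectrum in $\{T/2\le|\xi|\le2T\}$, that $\sigma$ has spectrum in $[-2T^{1/2},2T^{1/2}]$, and that
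\begin{equation}\label{M}
\int_J|f(z)g(P(z))\sigma(P'(z))|\,dz\le MT^{-1/2}
\end{equation}
for every interval $J\subseteq I$ with $|J|\le T^{-1/2}$ and every real $P\in C^2(J)$ with $|P'|,|P''|\le C_0$. Let $\mathfrak m$ be a measure on $\Omega$ giving mass at most $\mathfrak m_*$ to every ball of radius $\kappa^{-n-1}T^{-1}$. Then
\[
\int_\Omega\Big|\frac1\kappa\int_If(z)g(w_u(z))\sigma(w_u'(z))\,dz\Big|^qd\mathfrak m(u)\lessapprox\mathfrak m_*\Big(1+TM^{q-2}\kappa^{-1}\|f\|_{L^2(I)}^2\|g\|_2^2\Big).
\]
\end{lemma}

The rest of this section proves Proposition~\ref{Minor}. We may assume that $T$ is large.

\subsection{Reduction to compositions}
Put $L=\max(1,T/D)\le T^{1-1/\theta}$ and $g=\mu_D*\psi_T$. Directly from the definitions, for every interval $J$,
\begin{equation}\label{gbounds}
|g(x)|\lessapprox L(1+L\|Dx\|)^{-4},\qquad\int_J|g|\lessapprox|J|+D^{-1},\qquad\|g\|_2^2\le\|g\|_1\|g\|_\infty\lessapprox L.
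\end{equation}
By a partition of unity, we may assume that $\chi$ is supported where $b\in Q$ and $\phi_b(x)\in Z$. Here $Q$ is a closed square and $Z$ is a closed interval of the same side. They are centred at $b_0$ and $\phi_{b_0}(x_0)$, for some point $(b_0,x_0)$ of the original support, and are as small as we wish in terms of that point and $s$.

For each $c$ choose, in a Borel way, a value $r(c)$ attaining the supremum in \eqref{minorest}. Push $\nu$ forward by $c\mapsto(c,r(c))$, restrict to $Q$, and denote the result again by $\nu$. Thus $\nu(J\times\R)\le|J|^s$. For a suitable unimodular function $\zeta$, the left side of \eqref{minorest} equals $\int Ag\,d\mu_D$, where
\[
AF(x)=\int_Q\zeta(b)\chi(b,x)F(\phi_b(x))\,d\nu(b).
\]
The function $G=Ag$ satisfies $\sum_{k\in\Z}|G(k/D)|^2\le D\|G\|_2^2+2\|G\|_2\|G'\|_2$. By Cauchy--Schwarz,
\[
\Big|\int G\,d\mu_D\Big|^2\lessapprox L\big(\|G\|_2^2+\|G'/T\|_2^2\big).
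\]
Now $G'/T=G_1/T+G_2$, where $G_1$ and $G_2$ have the same form as $G$, with $(\chi,\psi)$ replaced by $(\partial_x\chi,\psi)$ and $(\chi\phi_b',\psi')$. It therefore suffices to prove, for arbitrary $\nu$ and $\zeta$ as above, that
\begin{equation}\label{goal}
L\|Ag\|_2^2\lesssim T^{-\delta}\quad\text{for some }\delta>0.
\end{equation}

Let $m$ be even. For $u=(b_1,\dots,b_m)\in Q^m$, with $b_i=(c_i,r_i)$, put
\[
w_u=\phi_{b_m}\circ\dots\circ\phi_{b_1}.
\]
If $Q$ and $Z$ are small in terms of $m$, then $w$ is analytic near $Q^m\times Z$. As each $\phi_b$ is an involution, $A^*$ has the same form as $A$, with a different amplitude. Expanding, we find a fixed smooth function $a$ such that
\begin{equation}\label{expand}
\langle(A^*A)^{m/2}g,g\rangle\le\int_{Q^m}\Big|\int_Za(u,z)\overline{g(z)}g(w_u(z))\,dz\Big|\,d\nu^m(u).
\end{equation}

We shall use Lemma~\ref{curves} for this family, with $n=2m-1$ and $\mathfrak m=\nu^m$. Suppose that $\sigma$ is as in the lemma and that \eqref{M} holds with $f=\overline g$ and $M\ge1$. Integration by parts removes the factor $a$, at the cost of replacing $f$ by $\overline g1_{(-\infty,y]}$ with $y\in I$. By \eqref{gbounds} and H\"older's inequality, every admissible cube of side $\kappa\ge T^{-1/4}$ then satisfies
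\begin{equation}\label{cube}
\int_\Omega\Big|\int_Ia\,\overline g\,g(w_u)\,\sigma(w_u')\,dz\Big|\,d\nu^m\lessapprox\kappa\,\nu^m(\Omega)^{1-1/q}\Big(M^{q-2}L^2\,T\,(\kappa^{-2m}T^{-1})^{ms}\Big)^{1/q}.
\end{equation}

To locate the admissible cubes we study $W=\det\mathcal J$, which is the Wronskian of the functions $\partial_{u_i}w$. Put $x_0=z$, $x_i=\phi_{b_i}(x_{i-1})$, and
\[
t_i=(x_i/r_i)^{c_i}=1-(x_{i-1}/r_i)^{c_i},\qquad\Upsilon(t)=t\log t+(1-t)\log(1-t).
\]
With $x_{i-1}$ fixed, implicit differentiation gives $\partial_{r_i}\log x_i=1/(r_it_i)$ and $\partial_{c_i}\log x_i=-\Upsilon(t_i)/(c_i^2t_i)$. By the chain rule, with primes denoting derivatives in $z$,
\begin{equation}\label{variation}
\partial_{r_i}w=\frac{c_i}{r_i}\,\frac{w'}{t_i'},\qquad\partial_{c_i}w=-\frac{\Upsilon(t_i)}{c_i}\,\frac{w'}{t_i'}.
\end{equation}

\subsection{Compositions of two maps}\label{two}
\begin{proof}[Proof of Proposition~\ref{Minor} under assumption i)]
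Take $m=2$, so that $n=3$ and $q=12$. Write $b_1=(c,r)$ and $h=(h_1,h_2)=b_2-b_1$.

\smallskip\noindent\textbf{Step 1: The Wronskian and the set $\mathcal O$.}
Use the variable $v=\log x_1$, and put $y_i=(x_1/r_i)^{c_i}$, so that $y_1=t_1$ and $y_2=1-t_2$. By \eqref{variation}, $W$ equals a nonvanishing analytic factor times the Wronskian in $v$ of
\[
1/y_1,\qquad1/y_2,\qquad\Upsilon(y_1)/y_1,\qquad\Upsilon(y_2)/y_2.
\]
The first two functions have Wronskian $(c_1-c_2)/(y_1y_2)$ and are annihilated by $(\partial_v+c_1)(\partial_v+c_2)$. This operator sends the last two to $c_1c_2Y_1$ and $c_1c_2Y_2$, where
\[
Y_1=\log\frac{y_1}{1-y_1}+\frac{c_1}{c_2(1-y_1)},\qquad Y_2=\log\frac{y_2}{1-y_2}+\frac{c_2}{c_1(1-y_2)}.
\]
Row operations therefore give $|W|\simeq|h_1||E|$, with $E=\Wr_v(Y_1,Y_2)=\Wr_v(Y_1,Y_2-Y_1)$.

Write $y=y_1$. Expanding in $h$, we have $Y_1=Y+O(|h|)$ and $Y_2-Y_1=h_1U_1+h_2U_2+O(|h|^2)$, where
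\[
Y=\log\frac y{1-y}+\frac1{1-y},\qquad U_1=\frac1c\Big(\frac{\log y}{(1-y)^2}+\frac2{1-y}\Big),\qquad U_2=-\frac c{r(1-y)^2}.
\]
Thus $E=h_1E_1+h_2E_2+O(|h|^2)$, with $E_i=\Wr_v(Y,U_i)$. The functions $U_1,U_2$ are linearly independent and meromorphic at $y=1$, while $Y$ has a logarithmic branch point there. So no nontrivial combination of $U_1,U_2$ is a multiple of $Y$, and $E_1,E_2$ are linearly independent.

Since $w_u$ is the identity when $h=0$, we also have $w_u(z)=z+h_1V_1+h_2V_2+O(|h|^2)$. By \eqref{variation}, $V_1$ and $V_2$ are nonzero multiples of $z^{1-c}\Upsilon((z/r)^c)$ and $z^{1-c}$. For $c\ne1$ the function $V_2''$ is nonzero and bounded near $z=r$, whereas $V_1''$ is unbounded there. Hence $V_1'',V_2''$ are linearly independent.

We define $\mathcal O$ as the set of $(c,r,x)\in\mathcal D$ such that $\Wr_z(E_1,E_2)$ and $\Wr_z(V_1'',V_2'')$ are both nonzero at $z=\phi_{c,r}(x)$. The properties of $\mathcal O$ stated in the introduction follow from homogeneity and analyticity.

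\smallskip\noindent\textbf{Step 2: Sublevel sets.}
Let $F$ be either $E$ or $w_u''$. The expansions above may be differentiated in $z$. Since $(b_0,x_0)\in\mathcal O$, for small $Q$ and $Z$ they give $|F|+|F'|\gtrsim|h|$ and $|F'|+|F''|\lesssim|h|$. As $Z$ is short, for each $u$ one of $|F|$ and $|F'|$ is $\gtrsim|h|$ on all of $Z$. Hence, for $h\ne0$, the function $F$ has at most one zero in $Z$, and
\begin{equation}\label{sublevel}
|\{z\in Z:|F|\le\tau\}|\lesssim\tau/|h|\qquad(\tau>0).
\end{equation}
When $h=0$ the matrix $\mathcal J$ has rank at most $2$, so its third singular value is $O(|h|)$. It follows that $\mathfrak s\gtrsim|W|/|h|$, and \eqref{sublevel} yields $|\{z\in Z:\mathfrak s\le\kappa\}|\lesssim\min(1,\kappa/|h_1|)$. Integrating in $u$, we obtain for $\kappa\ge T^{-1/4}$ the following bounds in $Q^2\times Z$:
\begin{equation}\label{degenerate}
|\{\mathfrak s\le\kappa\}|\lessapprox\kappa,\qquad(\nu^2\times dz)\{\mathfrak s\le\kappa\}\lesssim\kappa^s.
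\end{equation}

\smallskip\noindent\textbf{Step 3: Removing the rational slopes.}
Fix $\eps>0$. We construct $\sigma$ as in Lemma~\ref{curves} such that \eqref{M} holds with $f=\overline g$ and $M\lessapprox1$, and such that
\begin{equation}\label{resonant}
\int_{Q^2}\int_Z|g(z)g(w_u(z))|\,|1-\sigma(w_u'(z))|\,dz\,d\nu^2(u)\lessapprox L^2T^{\eps-1/4}.
\end{equation}
If $T\le D$ we take $\sigma=1$. Otherwise put $\ell=DT^{-1/2}=T^{1/2}/L$ and
\[
\mathfrak M=\{\alpha\in\R:\|k\alpha\|\le1/\ell\text{ for some integer }1\le k\le L\}.
\]
Let $\mathfrak M_j$ be the $jT^{\eps-1/2}$-neighbourhood of $\mathfrak M$, and set $\sigma=1_{\R\setminus\mathfrak M_1}*\Phi_{T^{1/2}}$. Then $\sigma$ is negligible on $\mathfrak M$, and $1-\sigma$ is negligible outside $\mathfrak M_2$.

To check \eqref{M}, we may assume that $P'$ takes a value $\alpha\notin\mathfrak M$ somewhere on $J$. Write $z=(j+t)/D$ with $j\in\Z$ and $|t|\le1/2$. On $J$ we have $DP(z)=\alpha(j+t)+\beta+O(1/L)$ for some $\beta$. By \eqref{gbounds},
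\[
|g(z)g(P(z))|\lessapprox L^2(1+L|t|)^{-2}(1+L\|\alpha j+\beta\|)^{-2}.
\]
So the integral in \eqref{M} is $\lessapprox LD^{-1}\sum_j(1+L\|\alpha j+\beta\|)^{-2}$, where $j$ runs over $O(\ell)$ consecutive integers. By Dirichlet's theorem there is a reduced fraction $k'/k$ with $k\le\ell$ and $|k\alpha-k'|\le1/\ell$. Since $\alpha\notin\mathfrak M$, we have $k>L$. In any block of $k$ consecutive $j$, the points $\alpha j+\beta$ lie within $1/k$ of distinct points of a translate of $k^{-1}\Z/\Z$. Each block thus contributes $O(k/L)$, and the whole sum is $O(\ell/L)$. This proves \eqref{M} with $M\lessapprox1$.

For \eqref{resonant}, note that $\mathfrak M_2\cap[-C_0,C_0]$ is a union of $O(L^2)$ intervals of total length $O(L^2T^{\eps-1/2})$. By Step~2, $w_u'$ has at most two intervals of monotonicity. So $\{z:w_u'(z)\in\mathfrak M_2\}$ is a union of $O(L^2)$ intervals, and by \eqref{sublevel} their total length is at most a constant times
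\[
\inf_{\tau>0}\big(\tau/|h|+L^2T^{\eps-1/2}/\tau\big)\lesssim LT^{\eps-1/4}|h|^{-1/2}.
\]
By \eqref{gbounds}, the inner integral in \eqref{resonant} is $\lessapprox L(LT^{\eps-1/4}|h|^{-1/2}+L^2/D)$. The first term dominates. Since $s>\mathfrak d(\theta)>1/2$, we have $\int|h|^{-1/2}d\nu^2\lesssim1$, and \eqref{resonant} follows.

\smallskip\noindent\textbf{Step 4: Summing over cubes.}
In \eqref{expand} we insert the factor $\sigma(w_u')$, at the cost \eqref{resonant}. Subdivide $Q^2\times Z$ dyadically, and select the maximal admissible cubes of side at least $T^{-1/4}$. Outside them $\mathfrak s\lesssim T^{-1/4}$, so by \eqref{gbounds} and \eqref{degenerate} this region contributes $\lessapprox L^2T^{-s/4}$.

On a selected cube of side $\kappa$, maximality gives $\mathfrak s\lesssim\kappa$. By \eqref{degenerate} there are $\lessapprox\kappa^{-4}$ such cubes $\Omega\times I$, and the sum of $\nu^2(\Omega)$ over them is $\lesssim\kappa^{s-1}$. By \eqref{cube} and H\"older's inequality, together they contribute
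\[
\lessapprox\kappa\,\kappa^{11(s-1)/12}\big(\kappa^{-4}L^2\kappa^{-8s}T^{1-2s}\big)^{1/12}=\big(\kappa^{3s-3}L^2T^{1-2s}\big)^{1/12}\le\big(L^2T^{(7-11s)/4}\big)^{1/12}.
\]
There are $O(\log T)$ values of $\kappa$, and $\eps$ is arbitrary. Therefore
\[
L\|Ag\|_2^2\lessapprox L^3T^{-s/4}+\big(L^{14}T^{(7-11s)/4}\big)^{1/12}\le T^{(12(1-1/\theta)-s)/4}+T^{11(\mathfrak d(\theta)-s)/48}.
\]
Since $1-1/\theta<1/14$, we have $12(1-1/\theta)<\mathfrak d(\theta)<s$. Both exponents are negative, and \eqref{goal} follows.
\end{proof}

\subsection{Long compositions}
We may assume that $Q$ is so small that all ratios $c_i/c_j$ lie in $(1/2,2)$.

\begin{lemma}\label{free}
If $u\in Q^m$ and $c_i\ne c_{i+1}$ for all $1\le i<m$, then $W(u,\cdot)$ does not vanish identically on $Z$.
\end{lemma}

\begin{proof}
We complexify the variables $v_k=\log x_k$. Let $\Sigma_0=\mathbb C$, and let $\Sigma_j\subseteq\mathbb C^{j+1}$ be defined by
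\[
e^{c_kv_{k-1}}+e^{c_kv_k}=r_k^{c_k},\qquad1\le k\le j.
\]
This is a smooth complex curve on which every $v_k$ is a local coordinate.

We first show that $t_j=1-r_j^{-c_j}e^{c_jv_{j-1}}$ has a zero $o_j$ on $\Sigma_{j-1}$; such a zero is necessarily simple. Put $B_k=\log r_k+2\pi ic_k^{-1}\Z$ and $B_0=\emptyset$. Since $c_k/c_{k+1}\notin\Z$, no coset of $2\pi ic_{k+1}^{-1}\Z$ is contained in $B_k$. So we may choose $v_{j-1}\in B_j\setminus B_{j-1}$. Whenever $v_k\notin B_k$ and $k\ge1$, the solutions $v_{k-1}$ of the $k$-th equation form a coset of $2\pi ic_k^{-1}\Z$, and we choose one outside $B_{k-1}$. This constructs $o_j$.

The curve $\Sigma_j$ is the covering of $\Sigma_{j-1}\setminus\{t_j=0\}$ defined by $\log t_j$. A small loop around $o_j$ acts transitively on a fibre. By induction, every $\Sigma_j$ is connected.

Suppose that $W(u,\cdot)$ vanishes identically. Then the analytic functions in \eqref{variation} are linearly dependent. This gives a relation between vector fields,
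\[
\sum_{k=1}^j\big(\alpha_k+\beta_k\Upsilon(t_k)\big)\frac{\partial}{\partial t_k}=0,\qquad(\alpha_j,\beta_j)\ne(0,0),
\]
on a real arc of $\Sigma_j$. The $k$-th term is holomorphic on $\Sigma_k$, because $\log t_k$ and $\log(1-t_k)$ are affine functions of $v_k$ and $v_{k-1}$. So the relation holds on all of $\Sigma_j$.

Going once around $o_j$ adds $2\pi i\beta_jt_j\,\partial/\partial t_j$ to the last term and fixes the others. Hence $\beta_j=0$. Consequently $\alpha_j\ne0$, $j\ge2$, and the relation holds on $\Sigma_{j-1}$. Near $o_{j-1}$ use the coordinate $t=t_{j-1}$. There $1-t_j$ is a nonzero multiple of $t^{c_j/c_{j-1}}$. The relation says that
\[
\alpha t^{1-c_j/c_{j-1}}+\beta_{j-1}t\log t
\]
is holomorphic at $t=0$ for some $\alpha\ne0$. This is impossible, since $1-c_j/c_{j-1}\in(-1,1)\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Minor} under assumption ii)]
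Choose an even $m$ with $ms\ge2$, and put $\Pi(u)=\prod_{i<m}(c_i-c_{i+1})$. The ring of germs of real analytic functions on a compact cube is Noetherian \cite{Fri}. So there is $j_0\ge1$ such that, on $Q^m\times Z$, the vanishing of $\partial_z^jW$ for all $j\le j_0$ implies its vanishing for all $j$. By Lemma~\ref{free}, $\Pi=0$ at every such point. \L ojasiewicz's inequality \cite[Theorem~6.4]{BM} then gives a constant $C$ with
\[
\sum_{j\le j_0}|\partial_z^jW(u,z)|\gtrsim|\Pi(u)|^C\qquad\text{on }Q^m\times Z.
\]
If $|\Pi(u)|\ge\tau$, split $Z$ into $O(\tau^{-C})$ intervals on each of which one of these derivatives is $\gtrsim\tau^C$ in absolute value. The van der Corput sublevel set estimate gives $|\{z:|W|\le\kappa\}|\lesssim\tau^{-2C}\kappa^{1/j_0}$ for $\kappa\le1$. Also $\nu^m\{|\Pi|<\tau\}\lesssim\tau^{s/m}$ and $|W|\lesssim\mathfrak s$. Taking $\tau$ to be a small power of $\kappa$, we find $\beta>0$ such that
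\[
(\nu^m\times dz)\{\mathfrak s\le\kappa\}\lesssim\kappa^\beta.
\]

Partition $Q^m\times Z$ into cubes of a single side $\kappa\ge T^{-1/4}$. The cubes that are not admissible contribute $\lessapprox L^2\kappa^\beta$ to \eqref{expand}. To the others we apply \eqref{cube} with $\sigma=1$ and $M\lessapprox L^2$. Since $ms\ge2$, they contribute $\lessapprox L^2\kappa^{-O_m(1)}T^{-1/q}$. Choose $\kappa$ comparable to a small negative power of $T$. Then $\langle(A^*A)^{m/2}g,g\rangle\lesssim L^2T^{-\delta_0}$, with $\delta_0>0$ independent of $\theta$. By the spectral theorem and Jensen's inequality,
\[
\|Ag\|_2^m\le\langle(A^*A)^{m/2}g,g\rangle\,\|g\|_2^{m-2}\lessapprox L^{m/2+1}T^{-\delta_0}.
\]
Hence $L\|Ag\|_2^2\lessapprox L^3T^{-2\delta_0/m}$, and \eqref{goal} holds if $3(1-1/\theta)<2\delta_0/m$. The partition of unity is finite, so one choice of $\theta>1$ works for all its pieces.
\end{proof}

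\section{Averages over families of curves}\label{decsec}
It remains to prove Lemma~\ref{curves}. We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}; see \cite{GLYZ} for the formulation with parallelepipeds.

\begin{theorem}[Decoupling for the moment curve]\label{dec}
Let $q=n(n+1)$ and $\mathsf G(y)=(y,y^2,\dots,y^n)$. For integers $1\le i\le K$ put
\[
\Theta_i=\Big\{\sum_{j=1}^n\lambda_j\mathsf G^{(j)}(i/K):|\lambda_j|\le K^{-j}\Big\}.
\]
If $F_i\in L^q(\R^n)$ has spectrum in $\mathsf G(i/K)+C\Theta_i$, then $\|\sum_iF_i\|_q\lesssim_{n,C,\eps}K^\eps(\sum_i\|F_i\|_q^2)^{1/2}$ for every $\eps>0$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{curves}]
Fix a small $\eps>0$, take $T$ large, and put $K=\lfloor T^\eps\rfloor$. Multiplicative constants may depend on $\eps$, but the exponent in $K^{O(1)}$ depends only on $n$. We omit negligible errors, which are absorbed by the term $1$ in the conclusion.

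\smallskip\noindent\textbf{Step 1: Passing to polynomials.}
Using a smooth partition of unity in frequency, split $g$ into $O(K^n)$ pieces, each with spectrum in an interval $|\xi-\xi_0|\le TK^{-n}$, where $|\xi_0|\simeq T$. Each piece is the convolution of $g$ with a kernel of bounded $L^1$ norm. Since \eqref{M} applies to $P$ plus any constant, the pieces satisfy the hypotheses up to constant factors. Also split $I$ into $K^n$ equal intervals. At the cost of a factor $K^{O(1)}$, we may work with one piece, still denoted by $g$, and one interval $I_0$.

Choose $d=d(\eps)\ge n+1$ with $K^{-d}\le T^{-10}$. Let $\mathcal P$ be the space of real polynomials of degree at most $d$, and let $P_u\in\mathcal P$ be the Taylor polynomial of $w_u$ at an endpoint of $I_0$. For an interval $J\subseteq I_0$ and $P\in\mathcal P$ put
\[
\mathcal A_J(P)=\frac1{|J|}\int_Jf(z)g(P(z))\sigma(P'(z))\,dz.
\]
By Bernstein's inequality, replacing $w_u$ by $P_u$ changes the average over $I_0$ by $O(1/T)$. Since $\mathfrak m(\Omega)\lesssim T^{n+1}\mathfrak m_*$, it suffices to estimate $\int|\mathcal A_{I_0}(P_u)|^qd\mathfrak m(u)$.

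The matrix $\mathcal J$ varies by $O(\kappa)$ on our cube. If $C_0$ is large, admissibility therefore implies that $\sum_{j\le n}|(w_u-w_{u'})^{(j)}(z)|\ge\kappa|u-u'|$ for $u,u'\in\Omega$ and $z\in I$. Passing to Taylor polynomials changes this sum on $I_0$ by $O(|I_0||u-u'|)=o(\kappa|u-u'|)$. Hence at every point of $I_0$, and for every $k$,
\begin{equation}\label{jets}
|P_u^{(k)}|\lesssim1,\qquad|(P_u-P_{u'})^{(k)}|\lesssim|u-u'|\lesssim\kappa^{-1}\sum_{j=0}^n|(P_u-P_{u'})^{(j)}|.
\end{equation}
We may also assume that $|P_u'|,|P_u''|\le C_0-1$ on $I_0$.

\smallskip\noindent\textbf{Step 2: The quantity to be iterated.}
For $J\subseteq I_0$ with $|J|\ge T^{-1/2}$, define a norm on $\mathcal P$ by
\[
\|P\|_J=TK^{-n}\sup_J|P|+T|J|\sup_J|P'|.
\]
It increases with $J$. Let $d_JP$ be the Lebesgue measure on $\mathcal P$ that gives mass $1$ to its unit ball. Below, $\Lambda$ always denotes a number comparable to $T^{\eps^2/(d+1)}$. Put
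\[
\mathcal N_J(\Lambda)=\bigcup_{u\in\Omega}\{P:\|P-P_u\|_J<\Lambda\},\qquad S_J(\Lambda)=\int_{\mathcal N_J(\Lambda)}|\mathcal A_J(P)|^q\,d_JP.
\]
Markov's inequality gives $|P^{(j)}|\lesssim T^{-1}|J|^{-j}\|P\|_J$ on $J$ for $j\ge1$. Combining this with \eqref{jets} and $|J|\le K^{-n}$, we get
\begin{equation}\label{separate}
|u-u'|\lesssim\kappa^{-1}T^{-1}|J|^{-n}\|P_u-P_{u'}\|_J.
\end{equation}

Fix $z_0\in J$. The function $P\mapsto e(-\xi_0P(z_0))\mathcal A_J(P)$ is $O(T^2)$, and its spectrum consists of linear functionals
\[
P\mapsto(\xi-\xi_0)P(z)+\xi_0(P(z)-P(z_0))+\eta P'(z),\qquad z\in J,\ |\xi-\xi_0|\le TK^{-n},\ |\eta|\le2T^{1/2}.
\]
All of these are $O(\|P\|_J)$. The function is thus reproduced by convolution with a Schwartz kernel adapted to the unit ball, and so
\begin{equation}\label{const}
|\mathcal A_J(P)|^q\lesssim\int_{\|\widetilde P-P\|_J<\Lambda}|\mathcal A_J(\widetilde P)|^q\,d_J\widetilde P.
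\end{equation}
By \eqref{separate}, for each $\widetilde P$ the set $\{u:\|P_u-\widetilde P\|_{I_0}<\Lambda\}$ is covered by $K^{O(1)}$ balls of radius $\kappa^{-n-1}T^{-1}$. Hence
\begin{equation}\label{start}
\int_\Omega|\mathcal A_{I_0}(P_u)|^q\,d\mathfrak m(u)\lesssim K^{O(1)}\mathfrak m_*S_{I_0}(\Lambda).
\end{equation}

\smallskip\noindent\textbf{Step 3: One application of decoupling.}
Let $J=[z_0,z_0+\rho]\subseteq I_0$ with $\rho\ge K^nT^{-1/2}$, and split $J$ into consecutive equal intervals $J_1,\dots,J_K$. We claim that
\begin{equation}\label{step}
S_J(\Lambda)\lesssim T^{2\eps^2}\,\frac1K\sum_{i=1}^KS_{J_i}(4\Lambda).
\end{equation}

For $t\in\R^n$ put $Q_t(z)=\xi_0^{-1}\,t\cdot\mathsf G((z-z_0)/\rho)$, and identify $\R^n$ with the subspace $\{Q_t\}$ of $\mathcal P$. Then $\|Q_t\|_J\simeq|t|$, and
\begin{equation}\label{plank}
\|Q_t\|_{J_i}\simeq T|J_i|\sup_{J_i}|Q_t'|\simeq\sum_{j=1}^nK^{-j}|t\cdot\mathsf G^{(j)}(i/K)|.
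\end{equation}
Here the second equivalence is Taylor's formula. The first holds because the last sum is $\gtrsim K^{-n}|t|$. Consequently $\mathcal T_i=\{t:\|Q_t\|_{J_i}\le\Lambda\}$ is comparable to $\Lambda$ times the polar body of $\Theta_i$. It is covered by $O(K^{1+\dots+n})=O(K^{q/2})$ Euclidean balls of radius $\Lambda$.

Fix $P\in\mathcal P$, and let $U=\{t:P+Q_t\in\mathcal N_J(\Lambda)\}$. The spectrum of $t\mapsto\mathcal A_{J_i}(P+Q_t)$ consists of points
\[
\frac\xi{\xi_0}\mathsf G(y)+\frac\eta{\xi_0\rho}\mathsf G'(y)=\mathsf G(y)+O(K^{-n}),\qquad\frac{i-1}K\le y\le\frac iK.
\]
Let $m_i$ be the convolution of $1_{U+\mathcal T_i}$ with a Schwartz kernel of integral $1$ which is adapted to the polar body of $\Theta_i$ and has spectrum in $\Theta_i$. Then $|m_i|\lesssim1$. Moreover, $1-m_i$ is negligible on $U$, and the $L^1$ norm of $m_i$ outside $U+2\mathcal T_i$ is negligible.

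Theorem~\ref{dec} applies to the functions $F_i(t)=m_i(t)\mathcal A_{J_i}(P+Q_t)$. Use $\mathcal A_J=K^{-1}\sum_i\mathcal A_{J_i}$ and H\"older's inequality, and then integrate over the cosets of $\R^n$ in $\mathcal P$. All sets involved have measure bounded by a power of $T$, so the errors remain negligible. We obtain
\begin{equation}\label{afterdec}
S_J(\Lambda)\lesssim K^{\eps-q/2-1}\sum_{i=1}^K\int_{\mathcal N_J(\Lambda)+2\mathcal T_i}|\mathcal A_{J_i}(P)|^q\,d_JP.
\end{equation}

Now apply \eqref{const} to $\mathcal A_{J_i}$ and change the order of integration. Only $\widetilde P\in\mathcal N_{J_i}(4\Lambda)$ occur. So \eqref{step} will follow from \eqref{afterdec} once we show that, for each $\widetilde P$, the set
\[
\mathcal V=\{P\in\mathcal N_J(\Lambda)+2\mathcal T_i:\|P-\widetilde P\|_{J_i}<\Lambda\}
\]
has $d_J$-measure $O(\Lambda^{d+1}K^{q/2})$.

Take two elements of $\mathcal V$, arising from parameters $u$ and $u'$, and put $v=P_u-P_{u'}$. Then $\|v\|_{J_i}\le8\Lambda$. By \eqref{jets}, \eqref{separate} and $\rho\le\kappa K^{-n}$,
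\[
\rho^{n+1}\sup_J|v^{(n+1)}|\lesssim\rho^{n+1}\kappa^{-1}T^{-1}(K/\rho)^n\Lambda\le\Lambda/T.
\]
Taylor's formula at $z_0$ thus gives $v=v(z_0)+Q_t+v_*$ for some $t$, with $\|v_*\|_J\lesssim\Lambda$. Comparing derivatives on $J_i$ and using \eqref{plank}, we get $\|Q_t\|_{J_i}\lesssim\Lambda$. The constant $v(z_0)$ then has $J_i$-norm $O(\Lambda)$, and the norm of a constant does not depend on the interval. Therefore any two elements of $\mathcal V$ differ by an element of $C\mathcal T_i$ plus a polynomial of $J$-norm $O(\Lambda)$. It follows that $\mathcal V$ is covered by $O(K^{q/2})$ balls of radius $O(\Lambda)$ in the $J$-norm. This proves \eqref{step}.

\smallskip\noindent\textbf{Step 4: The final scale.}
Iterate \eqref{step}, starting from $I_0$, until the intervals have length $\rho\in[K^{n-1}T^{-1/2},K^nT^{-1/2})$. This takes at most $1/\eps$ steps. So $S_{I_0}(\Lambda)$ is bounded by $O(T^{2\eps})$ times the average of $S_J(\Lambda')$ over these intervals $J$, where $\Lambda'\simeq\Lambda$.

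Fix one such $J=[z_0,z_0+\rho]$. Every $P\in\mathcal N_J(\Lambda')$ satisfies $|(P-P_u)^{(j)}|\lesssim\Lambda T^{-1}\rho^{-j}$ on $J$, for some $u$ and all $j\ge1$. In particular $|P'|,|P''|\le C_0$, and \eqref{M} gives $|\mathcal A_J(P)|\lesssim M$.

Write $P(z)=\beta+\alpha(z-z_0)+P_*(z)$, with $P_*(z_0)=P_*'(z_0)=0$. The measure $d_JP$ is comparable to Lebesgue measure in the coordinates $TK^{-n}\beta$, $T\rho\alpha$ and $T\rho^jP^{(j)}(z_0)$, $2\le j\le d$. Since $T\rho^2\le K^{2n}$ and $T\rho^3\le1$, the coordinates of $P_*$ range over a set of measure $O(K^{2n}\Lambda^d)\le K^{O(1)}$. For fixed $P_*$ and $y\in J$ put
\[
G_y(\alpha,\beta)=\int_{z_0}^yf(z)g(P(z))\,dz.
\]
Plancherel's theorem, first in $\beta$ and then in $\alpha$, gives
\[
\iint|G_y|^2\,d\alpha\,d\beta=\int_{z_0}^y|f|^2\int\frac{|\widehat g(\xi)|^2}{|\xi|}\,d\xi\lesssim T^{-1}\|f\|_{L^2(J)}^2\|g\|_2^2.
\]
The derivative of $\sigma(P'(z))$ is $O(T^{1/2})$. Integrating by parts,
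\[
|\mathcal A_J(P)|\lesssim\rho^{-1}\Big(|G_{z_0+\rho}|+T^{1/2}\int_J|G_y|\,dy\Big).
\]
Since $T^{1/2}\rho\le K^n$, Minkowski's inequality yields
\[
S_J(\Lambda')\lesssim M^{q-2}\int_{\mathcal N_J(\Lambda')}|\mathcal A_J|^2\,d_JP\lesssim K^{O(1)}M^{q-2}\,T\rho^{-1}\|f\|_{L^2(J)}^2\|g\|_2^2.
\]
Average over $J$ and use \eqref{start}. This gives the required bound with a loss of $T^{O(\eps)}$, and $\eps$ is arbitrary.
\end{proof}

\end{document}
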